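# The mean action spectrum of an area-preserving surface map is dense in an interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth zero-flux area-preserving diffeomorphism of a compact surface with boundary, the closure of the set of mean actions of periodic orbits is an interval, if nonempty. Every subinterval contains the actions of at least quadratically many orbits. This answers a question of Hutchings. In genus zero, the interval consists of the actions of all invariant measures, and we obtain an explicit constant in the count. This strengthens and corrects a theorem of Deng and Xia.

## 1. Introduction

Let $S$ be a compact connected oriented surface with nonempty boundary and area form $\omega=d\beta$. Let $f$ be a $C^\infty$ diffeomorphism with zero flux, in the sense that
$$f^*\beta-\beta=dg .$$
This includes all area- and orientation-preserving diffeomorphisms of the disk, and those of the annulus that are isotopic to the identity.

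The *action* of an invariant probability measure is $\mathcal A(\mu)=\int g\,d\mu$. The action of normalized area is the Calabi invariant. The *mean action spectrum* $\mathcal S(f)$ is the set of actions of all periodic orbits.

All invariant probability measures on one cycle of boundary circles have the same action (§7), which we call a *boundary action*. Let $I(f)$ be the smallest closed interval containing $\mathcal S(f)$ and the boundary actions. Let $P(N,J)\in\mathbb N\cup\{\infty\}$ count the interior periodic orbits with least period at most $N$ and action in $J$.

### Previous results

- Deng and Xia [DX] state that, on the disk or annulus, two invariant measures with different actions force infinitely many periodic orbits. They do not locate the actions of these orbits. Qu [Q, §5] lists this as open.
- Hutchings [H1] compared the extremes of $\mathcal S(f)$ with the Calabi invariant on the disk. Extensions are due to Pirnapasov [P], Weiler [W], Qu [Q], Pirnapasov–Prasad [PP] and Hutchings [H2].
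- Bechara Senior, Le Calvez and Pirnapasov [BLP, Question 1.2], following [BHS], ask how the mean actions of periodic points compare with those of arbitrary points. They treat pseudo-rotations that are rotations on the boundary, and autonomous maps.
- Hutchings [H2] asked whether $\overline{\mathcal S(f)}$ is always a segment (see [ACPS, Question 1.1]). The best result I know is due to Alizadeh, Cristofaro-Gardiner, Pirnapasov and Shelukhin [ACPS]. For a disk map that is neither periodic nor a pseudo-rotation, they show that $\overline{\mathcal S(f)}$ *contains some* nontrivial interval, with period bounds inside that interval.

### New results

**Theorem A.** For every interval $J\subset I(f)$ of positive length,
$$\liminf_{N\to\infty}P(N,J)/N^2>0 .$$
Hence $\overline{\mathcal S(f)}=I(f)$ whenever $f$ has a periodic point. The Calabi invariant lies in $I(f)$.

**Theorem B.** If $S$ has genus zero, then
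$$I(f)=\{\mathcal A(\mu):\mu\text{ an invariant probability measure}\}.$$
Moreover, for every interval $J\subset I(f)$,
$$\liminf_{N\to\infty}\frac{P(N,J)}{N^2}\ge\frac6{\pi^2}\,\frac{|J|}{\|\beta\|},
\qquad
\|\beta\|:=\frac12\Big(\int_S\omega+\sum_{C}\Big|\int_C\beta\Big|\Big),$$
where $C$ runs over the boundary circles.

Neither theorem assumes anything about nondegeneracy, the boundary dynamics or the mapping class. For the disk of area one, and for $\mathbb R/\mathbb Z\times[0,1]$ with $\beta=y\,dx$, we have $\|\beta\|=1$. In the setting of [DX] we therefore obtain the following.

**Corollary C.** If $\mathcal A(\mu_1)\le a<b\le\mathcal A(\mu_2)$, then at least $\big(\tfrac6{\pi^2}(b-a)-o(1)\big)N^2$ periodic orbits of period at most $N$ have action in $(a,b)$.

The constant matches the twist map $(x,y)\mapsto(x+y,y)$ in small action windows near $y=1$, if each circle of periodic points is counted as two orbits.

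**A correction.** Theorem 1 of [DX] also asserts that there are orbits of every period $q>1/|\mathcal A(\mu_1)-\mathcal A(\mu_2)|$. This is false. Let $R$ be the rotation of the annulus by $1/n$, with $n\ge2$. Let $h$ be a monotone twist supported in a small disk whose $n$ images under $R$ are disjoint. All periods of $R\circ h^k$ are multiples of $n$. Yet the action of the orbit of the centre differs from the boundary action by a nonzero constant times $k$. (Compare [Q, Example 4.3].) This is why we count periods *up to* $N$.

I do not prove the first assertion of Theorem B in positive genus. The results are asymptotic in $N$, so they do not contain the period bounds of [ACPS].

### Method

We differentiate spectral invariants along deformations, as Irie does in [I]. The deformations add area along invariant sets. Hutchings [H2] does this along finitely many Reeb orbits, and Proposition 4 is an analogue of his theorem.

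The main new tool is Lemma 2. It smooths an *arbitrary* invariant measure by rapidly spinning tubes, in a way that is monotone in the radius of the tubes.

We then approximate the action, uniformly over all periodic orbits, by linking numbers with finitely many periodic orbits. This step uses the action–linking viewpoint of [BHS] and the continuity of Ghys's linking form [Gh]. Finally, Nielsen–Thurston theory counts orbits with prescribed linking.

## 2. A variational inequality

Let $Y$ be a closed oriented 3-manifold with a fibration $t:Y\to\mathbb R/\mathbb Z$ with connected fibres. A *Hamiltonian structure* is a closed 2-form $\Omega$ with $dt\wedge\Omega>0$. Its *field* $V$ is defined by $\iota_V\Omega=0$ and $dt(V)=1$. Its *area* is its integral over a fibre. It is *rational* if $[\Omega]$ is a real multiple of a rational class. This is automatic when the fibre is a sphere.

For every 1-form $\lambda$,
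$$\lambda\wedge\Omega=\lambda(V)\,dt\wedge\Omega. \tag{1}$$

For a finite signed $V$-invariant measure $\mu$, put $\langle\lambda,\mu\rangle=\int\lambda(V)\,d\mu$. Restricting to closed forms defines a class $[\mu]\in H_1(Y;\mathbb R)$. We write $\|\mu\|$ for the total variation and $\mathcal M$ for the compact convex set of invariant probability measures.

A closed orbit $\gamma$ has integer period $|\gamma|$, and we identify it with its measure in $\mathcal M$. An *orbit set of degree $n$* is a sum of closed orbits, with positive integer multiplicities, of total period $n$.

We use the following form of the Weyl law of [CPZ, EH].

**Spectral theorem** ([E, Theorem 1.6 and Corollary 1.16], using [CPPZ]). *Let $\Omega_0$ be a rational Hamiltonian structure of area $a_0$. For arbitrarily large $n$ there are functions $c_n:C^\infty(Y)\to\mathbb R$ with these properties.*

1. *$|c_n(H)-c_n(H')|\le n\|H-H'\|_{C^0}$.*
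2. *$c_n(H)=\int_Z\Omega_0+\int_\Gamma H\,dt-e(\Gamma_-)$. Here $\Gamma$ is an orbit set of degree $n$ for $\Omega_0+dH\wedge dt$, the cycle $\Gamma_-$ belongs to a fixed countable set, $e(\Gamma_-)$ depends only on $\Gamma_-$, and $Z$ is an integral 2-chain with $\partial Z=\Gamma-\Gamma_-$.*
3. *$\big(c_n(H)-c_n(H')\big)/n\to a_0^{-1}\int_Y(H-H')\,dt\wedge\Omega_0$.*

In the notation of [E], $c_n(H)=c_n(H,H_-)$ for a fixed nondegenerate $H_-$.

Let $\Lambda$ be the convex set of smooth 1-forms $\lambda$ for which $\Omega_\lambda=\Omega_0+d\lambda$ is a Hamiltonian structure. Put
$$\mathcal H(\lambda)=\int_Y\lambda\wedge\big(\Omega_0+\tfrac12d\lambda\big).$$
A smooth path $(\lambda_u)_{u\in[0,1]}$ in $\Lambda$ has *$n$-cost at most $b$* if $\langle\partial_u\lambda_u,\gamma\rangle\le b$ for every $u$ and every closed orbit $\gamma$ of $\Omega_{\lambda_u}$ with $|\gamma|\le n$. For a concatenation of smooth paths we add these bounds.

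**Lemma 1.** Let $\Omega_0$ be rational. Suppose that, for every $n$, some piecewise smooth path from $0$ to $\lambda$ has $n$-cost at most $b$. Then $\mathcal H(\lambda)\le a_0b$.

*Proof.* We first transfer $c_n$ to $\Lambda$ by Moser's method. Given $\lambda\in\Lambda$ and $s\in[0,1]$, there are a unique vertical vector field $X_s$ and function $h_s$ with
$$\lambda+\iota_{X_s}\Omega_{s\lambda}=h_s\,dt.$$
Let $\Psi_s$ be the flow of $X_s$, and put $H_\lambda=\int_0^1h_s\circ\Psi_s\,ds$. Differentiating in $s$ gives
$$\Psi_1^*\Omega_\lambda=\Omega_0+dH_\lambda\wedge dt,
\qquad
\int_cH_\lambda\,dt=\int_{\Psi_1c}\lambda+\int_{\{\Psi_sc\}_{0\le s\le1}}\Omega_0$$
for every loop $c$. Also $\Psi_s^*(dt\wedge\Omega_{s\lambda})=dt\wedge\Omega_0$, so
$$\int H_\lambda\,dt\wedge\Omega_0=\int_0^1\!\!\int\lambda\wedge\Omega_{s\lambda}\,ds=\mathcal H(\lambda).$$

Set $C_n(\lambda)=c_n(H_\lambda)$. This function is $C^\infty$-continuous and Lipschitz along smooth paths. It satisfies $(C_n(\lambda)-C_n(0))/n\to\mathcal H(\lambda)/a_0$, and
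$$C_n(\lambda)=\int_Z\Omega_0+\int_\Gamma\lambda-e(\Gamma_-) \tag{2}$$
for some orbit set $\Gamma$ of $\Omega_\lambda$ of degree $n$, with $\partial Z=\Gamma-\Gamma_-$.

It remains to show that $C_n$ increases by at most $nb$ along a smooth path of $n$-cost at most $b$. Replace $\lambda_u$ by $\lambda_u+G\,dt$ with $G$ small and generic. By parametric transversality and Sard's theorem, for almost every $u$ all simple closed orbits of period at most $n$ are nondegenerate. By compactness, the new path has $n$-cost at most $b+o(1)$ as $G\to0$.

Nondegenerate orbits lie on countably many smooth branches. So for almost every $u$, the number $C_n(\lambda_u)$ equals the value of one of countably many smooth functions of $u$ of the form (2). Since $\Gamma$ is tangent to $\ker\Omega_{\lambda_u}$, each of these functions has derivative
$$\int_\Gamma\partial_u\lambda_u\le n(b+o(1)).$$
Two locally Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Integrate in $u$ and let $G\to0$. ∎

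## 3. Spinning tubes

Fix a Hamiltonian structure $\Omega$ with field $V$, area $a$ and invariant volume $m=dt\wedge\Omega$. Every invariant measure has the form $\mu=\int\mu_t\,dt$, where the fibre measures $\mu_t$ are transported by the flow.

Choose a metric and a metric connection on the vertical tangent bundle. For $w\in Y$, take a parallel oriented orthonormal frame along the trajectory of $w$. The fibrewise exponential map then gives cylindrical coordinates $(t,r,\theta)$ around that trajectory. The form $d\theta$ does not depend on the frame.

Since $V$ is tangent to the axis, $|dr(V)|\le Cr$ and $|d\theta(V)|\le C$, uniformly in $w$. Fix $\kappa>C+1$ and put
$$\vartheta_w^\pm=\frac{d\theta\mp\kappa\,dt}{2\pi},\qquad q_w^\pm=r^2\vartheta^\pm_w,\qquad V_w^\pm=\partial_t\pm\kappa\,\partial_\theta .$$
The form $q_w^\pm$ is smooth across the axis and depends smoothly on $w$. The form $dq^\pm_w$ is positive on the fibres and has kernel $V_w^\pm$. Moreover,
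$$\pm\vartheta_w^\pm(V)\le-\tfrac1{2\pi},\qquad \vartheta_w^\pm(V^\pm_w)=0. \tag{3}$$

Fix a smooth nondecreasing $\chi:[0,\infty)\to[0,1]$, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For small $\tau>0$ and invariant $\mu$, define
$$\alpha^\pm_{\mu,\tau}=\int\big(1-\chi(r^2/\tau)\big)\,\vartheta_w^\pm\,d\mu_t(w),
\qquad
B^\pm_{\mu,\tau}=\frac1\tau\int\chi'(r^2/\tau)\,dq_w^\pm\,d\mu_t(w).$$
Locally in $t$, these are integrals over trajectories against a fixed measure. The integrand of $\alpha$ is singular on the axis. Differences of two such forms with the same $\mu$, and $\tau$-derivatives, are taken under the integral sign and are smooth.

The integrand of $B$ is $d\big(\chi(r^2/\tau)\vartheta_w^\pm\big)$, which has fibre integral one. This gives three facts.

**(T1)** $B$ is smooth and closed. For any two choices of sign and scale, $d(\alpha-\alpha')=B'-B$.

**(T2)** Let $\mu\ge0$, and let $\Omega'$ be a Hamiltonian structure with field $V$. Then $\Omega'+B^\pm_{\mu,\tau}$ is a Hamiltonian structure whose area is larger by $\|\mu\|$. Its field at $z$ is a weighted average of $V(z)$ and the vectors $V^\pm_w(z)$ with $\operatorname{dist}(z,w)\le\sqrt\tau$. It is therefore uniformly $O(\sqrt\tau)$-close to $V$.

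**(T3)** For every smooth $\lambda$, we have $\int\lambda\wedge B^\pm_{\mu,\tau}\to\langle\lambda,\mu\rangle$ as $\tau\to0$. In particular, $B^\pm_{\mu,\tau}$ is Poincaré dual to $[\mu]$.

**Lemma 2 (monotonicity).** There is $\tau_*>0$ such that, for $\tau\le\tau_*$ and $\mu,\Omega'$ as in (T2),
$$\pm\,\partial_\tau\alpha^\pm_{\mu,\tau}\wedge\big(\Omega'+B^\pm_{\mu,\tau}\big)\le0\quad\text{pointwise}.$$

*Proof.* We treat the sign $+$ and drop it from the notation. The other sign is symmetric. Write $\chi'_w=\chi'(r^2/\tau)\ge0$. Then $\partial_\tau\alpha=\tau^{-2}\int\chi'_w\,q_w\,d\mu_t$, with the same weight as in $B$. So the 3-form in question equals
$$\frac1{\tau^{2}}\int\chi_w'\,q_w\wedge\Omega'\,d\mu_t(w)
+\frac1{2\tau^3}\iint\chi'_w\chi'_{w'}\big(q_w\wedge dq_{w'}+q_{w'}\wedge dq_w\big)\,d\mu_t(w)\,d\mu_t(w').$$
The first term is nonpositive by (1) and (3).

Write the bracket in the second term, evaluated at $z$, as $E(z,w,w')\,dt\wedge\Omega$. The function $E$ is smooth on nearby triples in a common fibre, and symmetric in $w,w'$. It vanishes when $w=w'$, because $q_w\wedge dq_w=0$. By symmetry, its first derivatives vanish there too. In local coordinates we can thus write
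$$E(z,w,w')=\mathcal Q_{z,w,w'}(w-w')$$
for a continuous family of quadratic forms $\mathcal Q$.

When $w'=z$, the form $q_{w'}$ vanishes at $z$, and $dq_{w'}$ is a positive multiple of $\Omega$ there. By (3),
$$E(z,w,z)\le-c\operatorname{dist}(z,w)^2$$
for some $c>0$. Hence $\mathcal Q_{z,z,z}$ is negative definite. By continuity and compactness, $E\le0$ whenever the three points are sufficiently close. ∎

By (1) and Lemma 2, the following two deformations of $\Omega'+B$ have $n$-cost at most $0$ for every $n$. Here $\tau<\tau_0\le\tau_*$.

- *Shrinking $B^+$* from scale $\tau_0$ to $\tau$. This adds $\alpha^+_{\mu,\tau_0}-\alpha^+_{\mu,\tau}$ to $\lambda$.
- *Expanding $B^-$* from scale $\tau$ to $\tau_0$. This adds $\alpha^-_{\mu,\tau}-\alpha^-_{\mu,\tau_0}$ to $\lambda$.

These moves let the scale $\tau$ depend on $n$, while the endpoints in Lemma 1 stay fixed.

## 4. Periodic orbits bound invariant measures

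**Proposition 3.** Let $\Omega$ be rational, and let $\eta$ be a smooth 1-form with $\iota_Vd\eta=0$. Suppose $\langle\eta,\gamma\rangle\le M$ for all closed orbits $\gamma$. Then $\langle\eta,m\rangle\le aM$. If the fibre is a sphere, then $\langle\eta,\mu\rangle\le M$ for every $\mu\in\mathcal M$.

*Proof.* Let $\mu\ge0$ be an invariant measure of any mass whose fibre measures have no atoms. Take $\mu=0$ unless the fibre is a sphere. We have
$$\alpha^+_{\mu,\tau}-\alpha^-_{\mu,\tau}=-h_\tau\,dt,
\qquad
h_\tau=\frac\kappa\pi\int\big(1-\chi(r^2/\tau)\big)\,d\mu_t\ge0 .$$
Since there are no atoms, $h_\tau\to0$ uniformly as $\tau\to0$.

Fix $\varepsilon>0$ and $\tau_0\le\tau_*$. Fix $s>0$ so small that $\Omega+s\,d\eta$ is a Hamiltonian structure. Its field is $V$. Starting from the rational structure $\Omega_0=\Omega+B^+_{\mu,\tau_0}$, perform four moves:

1. Shrink $B^+$ to scale $\tau$.
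2. Add $-h_\tau\,dt$ linearly. This changes $B^+_{\mu,\tau}$ into $B^-_{\mu,\tau}$.
3. Add $s\eta$ linearly.
4. Expand $B^-$ to scale $\tau_0$.

Moves 1, 2 and 4 have cost at most $0$. During move 3 the field is $O(\sqrt\tau)$-close to $V$. By Arzelà–Ascoli, as $\tau\to0$ its closed orbits of period at most $n$ subconverge in $C^1$ to closed orbits of $V$, possibly multiply covered. So move 3 has $n$-cost at most $s(M+\varepsilon)$ once $\tau$ is small enough.

The endpoint $\lambda=s\eta-h_{\tau_0}dt$ does not depend on $\tau$. Lemma 1 gives
$$s\int\eta\wedge\Omega_0+\frac{s^2}2\int\eta\wedge d\eta-\int h_{\tau_0}\,dt\wedge(\Omega_0+s\,d\eta)\le s(M+\varepsilon)(a+\|\mu\|).$$
The third integral lies between $0$ and $(a+\|\mu\|)\max h_{\tau_0}$. Let $\tau_0\to0$, divide by $s$, and let $s,\varepsilon\to0$. We obtain
$$\langle\eta,m+\mu\rangle\le M(a+\|\mu\|).$$

Taking $\mu=0$ proves the first claim. Replacing $\mu$ by $K\mu$ and letting $K\to\infty$ proves the second claim for measures without fibrewise atoms. Every other ergodic measure is a closed orbit, so ergodic decomposition finishes the proof. ∎

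### Logarithmic forms

Let $Q$ be a finite union of closed orbits. A *logarithmic form* with poles in $Q$ is a closed 1-form $\zeta$ on $Y\setminus Q$ with the following property: for each $\gamma\subset Q$ there is $c_\gamma\in\mathbb R$ such that $\zeta-c_\gamma\,d\theta/2\pi$ extends smoothly across $\gamma$. Its *residue* is the signed invariant measure
$$\operatorname{res}\zeta=\sum_\gamma c_\gamma|\gamma|\,\gamma,$$
whose fibre measures have atoms of weights $c_\gamma$. Every class in $H^1(Y\setminus Q;\mathbb R)$ has a logarithmic representative, unique up to a smooth exact form.

Let $Y_Q$ be the blow-up that replaces each orbit of $Q$ by its torus of normal directions. Both $V$ and $\zeta$ extend smoothly to $Y_Q$. The return map on each boundary torus is a circle diffeomorphism, so $\zeta(V)$ has the same time average along all orbits in that torus.

For $\gamma\subset Q$, define $\langle\zeta,\gamma\rangle$ to be this average. In general, put
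$$\langle\zeta,\mu\rangle=\int_{Y\setminus Q}\zeta(V)\,d\mu+\sum_{\gamma\subset Q}\mu(\gamma)\langle\zeta,\gamma\rangle .$$
Enlarging $Q$ does not change this number.

**Proposition 4.** Let $\Omega$ be rational and $\zeta$ logarithmic. If $\langle\zeta,\gamma\rangle\le M$ for all closed orbits $\gamma$, then $\langle\zeta,m\rangle\le aM$.

*Proof.* Rescale $\Omega$ so that its class is rational. The function $\langle\zeta,\cdot\rangle$ on $\mathcal M$ is bounded and depends linearly on $[\zeta]\in H^1(Y\setminus Q;\mathbb R)$. By approximation, we may therefore assume that all $c_\gamma$ are rational.

Write $\operatorname{res}\zeta=\sigma_+-\sigma_-$ with $\sigma_\pm\ge0$ disjointly supported. The form
$$\zeta_\tau=\zeta-\alpha^-_{\sigma_+,\tau}+\alpha^+_{\sigma_-,\tau}$$
is smooth on $Y$, and $d\zeta_\tau=B^-_{\sigma_+,\tau}-B^+_{\sigma_-,\tau}$.

Fix a rational $s>0$. Fix $\tau_0\le\tau_*$ so small that the tubes around $Q$ are embedded and disjoint. Start from $\Omega_0=\Omega+sB^+_{\sigma_-,\tau_0}$, which is rational by (T3). Shrink $B^+$ to scale $\tau$, add $s\zeta_\tau$ linearly, and expand $B^-$ to scale $\tau_0$. The endpoint is $\lambda=s\zeta_{\tau_0}$.

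We claim that the middle move has $n$-cost at most $s(M+o(1))$ as $\tau\to0$. Let $\gamma'$ be a closed orbit, of period at most $n$, of a field $V'$ occurring in this move.

If $\gamma'$ misses the $\sqrt\tau$-tubes around the poles, then it is an orbit of $V$, and $\zeta_\tau=\zeta$ along it. The bound follows.

Otherwise $\gamma'$ stays within $O(\sqrt\tau)$ of one pole $\gamma$, because $|dr(V')|\le Cr$. Near $\gamma$ write
$$\zeta=c_\gamma\vartheta+\zeta_0,\qquad\zeta_\tau=c_\gamma\,\chi(r^2/\tau)\,\vartheta+\zeta_0 .$$
Here $\zeta_0$ is smooth and closed, and $\vartheta$ is $\vartheta^-$ if $c_\gamma>0$ and $\vartheta^+$ if $c_\gamma<0$. By (3) and (T2),
$$0\le c_\gamma\vartheta(V')\le c_\gamma\vartheta(V). \tag{4}$$

If $\gamma'=\gamma$, then $\langle\zeta_\tau,\gamma\rangle=\langle\zeta_0,\gamma\rangle\le\langle\zeta,\gamma\rangle$.

If $\gamma'\neq\gamma$, the first inequality in (4) gives $\langle\zeta_\tau,\gamma'\rangle\le\langle\zeta,\gamma'\rangle$. Let $\dot\theta=v(t,\theta)$ describe the flow on the torus over $\gamma$. The second inequality in (4) gives
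$$c_\gamma\dot\theta\le c_\gamma v(t,\theta)+O(\sqrt\tau)$$
along $\gamma'$. Comparison of scalar differential equations and continuity of rotation numbers yield $\langle c_\gamma\vartheta,\gamma'\rangle\le\langle c_\gamma\vartheta,\gamma\rangle+o(1)$. Also $\langle\zeta_0,\gamma'\rangle=\langle\zeta_0,\gamma\rangle$, since $\zeta_0$ is closed on the tube. This proves the claim.

Lemma 1 now gives
$$s\langle\zeta_{\tau_0},m\rangle+O(s^2)\le sM\big(a+s\|\sigma_-\|\big).$$
Divide by $s$ and let $s\to0$. Then let $\tau_0\to0$, using bounded convergence. ∎

## 5. Approximating action by linking

Let $\mathcal E$ be the space of finite real linear combinations of closed orbits. For $\nu\in\mathcal E$, abbreviate $\alpha_\nu=\alpha^+_{\nu,\tau_*}$ and $B_\nu=B^+_{\nu,\tau_*}$. Away from the poles, $d\alpha_\nu=-B_\nu$.

By Hodge theory, there is a continuous linear operator $D$ from smooth 2-forms to smooth 1-forms with $dD=\mathrm{id}$ on exact forms. By (T3), $\nu$ is a residue if and only if $[\nu]=0$. In that case the logarithmic forms with residue $\nu$ are exactly
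$$\alpha_\nu+DB_\nu+(\text{a smooth closed form}). \tag{5}$$

**Lemma 5.** The expression $L(\mu,\nu)=\langle\alpha_\nu+DB_\nu,\mu\rangle$ extends to a bilinear form on signed invariant measures that is jointly continuous on $\mathcal M\times\mathcal M$. (On the poles, the pairing is defined by blow-up as in §4.)

*Proof.* The map $\nu\mapsto B_\nu$ is continuous from $\mathcal M$ to smooth forms. This handles the term $\langle DB_\nu,\mu\rangle$.

For the other term, blow up the diagonal in the fibre product $Y\times_{\mathbb R/\mathbb Z}Y$. The product flow extends to this compact space. The function
$$K(z,w)=\big(1-\chi(r^2/\tau_*)\big)\,\vartheta^+_w(V(z))$$
extends continuously to it.

The invariant measure $\int\mu_t\times\nu_t\,dt$ depends continuously on $(\mu,\nu)$. It has an invariant lift to the blow-up, obtained by averaging any lift. Its restriction to the diagonal comes from common atoms, and so is carried by countably many closed orbits. Over each of these, the average of $K$ is determined by a rotation number.

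Thus the integral of $K$ is the same for all invariant lifts. It is bilinear, and it equals $\langle\alpha_\nu,\mu\rangle$ when $\nu\in\mathcal E$. Any limit of invariant lifts is an invariant lift of the limit, which proves continuity. ∎

**Lemma 6 (reciprocity).** Let $\zeta,\xi$ be logarithmic, and let $\eta$ be smooth with $\iota_Vd\eta=0$. Then
$$\langle\eta,\operatorname{res}\zeta\rangle=\int\zeta\wedge d\eta,
\qquad
\langle\xi,\operatorname{res}\zeta\rangle=\langle\zeta,\operatorname{res}\xi\rangle .$$

*Proof.* Put $\zeta^\tau=\zeta-\alpha^+_{\operatorname{res}\zeta,\tau}$, and define $\xi^\tau$ likewise. Stokes' theorem gives $\int\eta\wedge d\zeta^\tau=\int\zeta^\tau\wedge d\eta$. Letting $\tau\to0$ proves the first identity.

Near a pole $\gamma$ of either form, write $\zeta=c_\gamma\vartheta^++\zeta_0$ and $\xi=c'_\gamma\vartheta^++\xi_0$. For small $\tau$, the identity $\int\xi^\tau\wedge d\zeta^\tau=\int\zeta^\tau\wedge d\xi^\tau$ reads
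$$\sum_\gamma c_\gamma\int_\gamma\xi_0=\sum_\gamma c'_\gamma\int_\gamma\zeta_0 .$$
Adding $\sum c_\gamma c'_\gamma|\gamma|\langle\vartheta^+,\gamma\rangle$ to both sides gives the second identity. ∎

**Proposition 7.** Suppose $d\eta=\Omega_1-\Omega_2$, where $\Omega_1,\Omega_2$ are rational Hamiltonian structures with field $V$ and area $a_*$. For every $\varepsilon>0$ there is a logarithmic form $\xi$ such that
$$\|\operatorname{res}\xi\|\le2a_*+\varepsilon
\quad\text{and}\quad
|\langle\xi,\gamma\rangle-\langle\eta,\gamma\rangle|<\varepsilon\ \text{ for all closed orbits }\gamma .$$

*Proof.* Let $\mathcal P\subset\mathcal M$ be the closed convex hull of the closed orbits. Let $\mathcal F$ be the convex set of logarithmic forms with $\|\operatorname{res}\xi\|\le 2a_*+\varepsilon$. By (5) and Lemma 5, these forms define continuous affine functions on $\mathcal P$.

Suppose $\langle\eta,\cdot\rangle$ is not in their uniform closure. Apply Hahn–Banach in $C(\mathcal P)$, and take the barycentres of the positive and negative parts of the separating measure. This gives $\sigma=b_1\mu_1-b_2\mu_2$, with $b_i\ge0$ and $\mu_i\in\mathcal P$, such that
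$$\langle\eta,\sigma\rangle>\sup_{\xi\in\mathcal F}\langle\xi,\sigma\rangle. \tag{6}$$
Since $\mathcal F$ contains all smooth closed forms, $[\sigma]=0$. Hence $\langle\xi,\sigma\rangle=L(\sigma,\operatorname{res}\xi)$.

Fix finitely many closed orbits whose classes span the image of $\mathcal E$ in $H_1(Y;\mathbb R)$. Using them, any sequence in $\mathcal E$ whose classes tend to $0$ can be made null-homologous by corrections whose norms tend to $0$.

Approximate $\mu_1,\mu_2$ by finite convex combinations of closed orbits, and make this correction. Since $L$ is uniformly continuous on $\mathcal M\times\mathcal M$, inequality (6) survives. So we may assume that $\sigma=\operatorname{res}\zeta$ for a logarithmic form $\zeta$.

Put $m_i=dt\wedge\Omega_i$. Apply Proposition 4 to $\Omega_i$ and to all forms $c\zeta+(\text{smooth closed form})$ with $c\in\mathbb R$. By finite-dimensional separation, the point $a_*^{-1}(\langle\zeta,m_i\rangle,[m_i])$ lies in the closed convex hull of the points $(\langle\zeta,\gamma\rangle,[\gamma])$.

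Since $[m_1]=[m_2]$, we obtain $\nu_j\in\mathcal E$ with $\|\nu_j\|\le2a_*$, $[\nu_j]\to0$ and
$$\langle\zeta,\nu_j\rangle\to\langle\zeta,m_1-m_2\rangle=\int\zeta\wedge d\eta=\langle\eta,\sigma\rangle .$$
After correction, $\nu_j=\operatorname{res}\xi_j$ with $\xi_j\in\mathcal F$ for large $j$. Lemma 6 gives $\langle\xi_j,\sigma\rangle=\langle\zeta,\nu_j\rangle\to\langle\eta,\sigma\rangle$. This contradicts (6). ∎

## 6. Counting orbits with prescribed linking

We use the Nielsen–Thurston classification and Markov partitions [T, FLP], together with three further results.

**(N)** For a surface homeomorphism in Nielsen–Thurston form, distinct fixed points in the interior of a pseudo-Anosov piece lie in distinct essential Nielsen classes [JG]. Essential classes persist under isotopy.

**(PB)** Let $h$ be a homeomorphism of the closed annulus, isotopic to the identity, with a lift that moves the two boundary lines in opposite directions. If every essential simple closed curve in the interior meets its image, then this lift has a fixed point [Gu, LW].

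**(S)** An isolated fixed point of index zero of an area- and orientation-preserving surface homeomorphism can be removed, without creating others, by an area-preserving modification in an arbitrarily small neighbourhood [S].

**Proposition 8.** Let $\xi$ be logarithmic with poles in $Q$, and suppose $\Omega$ is exact on $Y\setminus Q$. Let $\gamma_1,\gamma_2\subset Q$, and let $J$ be a nonempty open interval between $\langle\xi,\gamma_1\rangle$ and $\langle\xi,\gamma_2\rangle$. Then
$$\liminf_{N\to\infty}N^{-2}\,\#\{\gamma:\ |\gamma|\le N,\ \langle\xi,\gamma\rangle\in J\}>0 .$$
If the fibre is a sphere, the lower limit is at least $\dfrac{12\,|J|}{\pi^2\|\operatorname{res}\xi\|}$.

*Proof.* **Step 1: normal form.** Let $\Sigma$ be a fibre of $Y_Q$ and $F$ its return map. There are at least two boundary circles, so either $\Sigma$ is an annulus or it has negative Euler characteristic.

In the second case, isotope $F$ relative to $\partial\Sigma$ to a homeomorphism $\Phi$ in Nielsen–Thurston form. Thus $\Phi$ permutes finitely many disjoint essential closed annuli, including a collar of each boundary circle. Each complementary piece has negative Euler characteristic, and an iterate of $\Phi$ is the identity or pseudo-Anosov on it. We model the pseudo-Anosov pieces by blowing up marked points of singular flat surfaces.

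If $\Sigma$ is an annulus, take $\Phi=F$ and regard $\Sigma$ as the only annulus.

Let $\tilde F,\tilde\Phi$ be lifts to the universal cover that correspond under the isotopy. Let $u$ be a primitive of the lift of $\xi|_\Sigma$. For a deck transformation $T$, write $\xi(T)$ for the constant $u\circ T-u$. Since $\xi$ is closed, its integral along the trajectory from $x$ to $F(x)$ is $u(\tilde F\tilde x)-u(\tilde x)+c$, for a constant $c$.

Write $\ell$ for Birkhoff averages of this function under $F$, and also for those of $u\circ\tilde\Phi-u+c$ under $\Phi$. On closed orbits of $F$, we have $\ell=\langle\xi,\cdot\rangle$. A fixed point of either $T^{-1}\tilde F^k$ or $T^{-1}\tilde\Phi^k$ has
$$\ell=c+\xi(T)/k. \tag{7}$$

On each boundary circle of an annulus, $\ell$ is constant, being determined by a rotation number. By (7), $\ell$ is also constant on each periodic piece.

Join a boundary circle over $\gamma_1$ to one over $\gamma_2$ by a chain of pieces and annuli. One of the following holds.

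- (i) Some pseudo-Anosov piece has two boundary values $\ell_1<\ell_2$ with $(\ell_1,\ell_2)\cap J\neq\emptyset$.
- (ii) Apart from finitely many points, $J$ is a finite disjoint union of open intervals $J_i$, each lying between the two boundary values of one annulus.

**Step 2: case (i) gives exponential growth.** Choose an open interval $J'\subset(\ell_1,\ell_2)\cap J$ that contains no value of $\ell$ on $\partial\Sigma$. Take a Markov partition for a pseudo-Anosov iterate $\Phi^k$ on the piece. Its transition graph is primitive, and its coding is boundedly finite-to-one.

The function $u$ has bounded oscillation on each lifted rectangle. So we can assign weights to the edges such that Birkhoff sums differ from the total weights of itineraries by a bounded amount.

Long orbit segments near the two boundary circles, closed up by paths of bounded length, give loops $W_1,W_2$ at a common vertex. Their mean weights per iterate of $\Phi$ are as close as we wish to $\ell_1,\ell_2$. For suitable $i_1,i_2\ge1$, the loops $W_1^{i_1}W_2^{i_2}$ and $W_2^{i_2}W_1^{i_1}$ have the same length $l$ and the same mean weight, which lies in $J'$. They are distinct, because commuting words have equal mean weights.

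Concatenating these two loops in all possible ways gives at least $\mathrm{const}\cdot2^j$ fixed points of $\Phi^{klj}$ in the interior of the piece, all with $\ell\in J'$. By (N) and (7), $F^{klj}$ has at least as many fixed points with $\ell\in J'$. None lies on $\partial\Sigma$. The lower limit in the proposition is therefore infinite.

**Step 3: orbits forced by an annulus.** Let $R$ be an annulus with distinct boundary values $\ell_\pm$, and let $n$ be its least period. Since the values differ, $\Phi^n$ preserves each boundary circle of $R$.

Choose a lifted strip $\tilde R$ with stabilizer $\langle T\rangle$. Choose a deck transformation $U$ such that $\phi=U^{-1}\tilde\Phi^n$ preserves $\tilde R$, and put $\psi=U^{-1}\tilde F^n$. Both $\phi$ and $\psi$ commute with $T$. If $\rho_\pm$ are the translation numbers of $\phi$ on the two sides of $\tilde R$, then
$$\ell_\pm=\ell_R(\rho_\pm),\qquad\ell_R(\rho):=c+\frac{\xi(U)+\rho\,\xi(T)}n .$$
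In particular, $\xi(T)\ne0$.

*Claim.* For each reduced fraction $p/q$ strictly between $\rho_-$ and $\rho_+$, the map $F$ has two distinct interior orbits with period dividing $nq$ and $\ell=\ell_R(p/q)$.

We first build a closed annulus $\hat R$. If $\Sigma$ is an annulus, take $\hat R=\Sigma$. Otherwise give $\Sigma$ a hyperbolic metric with geodesic boundary. Compactify $\tilde\Sigma$ to a disk, remove the two fixed points of $T$, and divide by $T$. The interior of the resulting annulus $\hat R$ covers the interior of $\Sigma$. The maps $\phi$ and $\psi$ extend to the compactification and agree on its boundary.

Their translation numbers on the two boundary lines are $\rho_\pm$. This is clear for a side of $R$ that lies in $\partial\Sigma$. Otherwise, consider the lifted piece adjacent to that side. Some $T^{-i}\phi^j$ with $j>0$ either is the identity on this piece or preserves a separatrix issuing from that side. The separatrix converges to an ideal point other than the fixed points of $T$. In both cases, $T^{-i}\phi^j$ fixes a point on the side of $\tilde R$ and an ideal point on the corresponding boundary line. Both translation numbers thus equal $i/j$.

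It follows that $\tilde h=T^{-p}\psi^q$ moves the boundary lines in opposite directions. The induced map $h$ of $\hat R$ preserves the lifted area on the interior. Hence the signed area between an essential simple closed curve and its image does not depend on the curve.

This signed area is zero. Indeed, a primitive of $\Omega$ on $Y\setminus Q$ restricts to a primitive $\beta_0$ of the area form for which $F^*\beta_0-\beta_0$ is exact, and we apply Stokes' theorem to a smooth curve. So every essential simple closed curve meets its image. This remains true after area-preserving modifications in finitely many small disjoint disks, since we can compute with a curve that avoids them.

Suppose the fixed points of $\tilde h$ project to at most one $F$-orbit. Modulo $T$, they form a compact discrete subset of the interior of $\hat R$, so there are finitely many. They all have the same index. The displacement of $\tilde h$ defines a vector field on $\hat R$ that is nonzero and tangent along the boundary, so the indices sum to zero. Every index is therefore zero.

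Removing these points by (S) contradicts (PB). This is Slaminka's argument for the second fixed point. Together with (7), it proves the claim.

**Step 4: the count in case (ii).** An interval of length $\delta$ contains $(3\delta/\pi^2+o(1))X^2$ reduced fractions with denominator at most $X$. Apply this with $X=N/n$ and $\delta=n|J_i|/|\xi(T)|$. Different fractions give different values of $\ell$. So $J_i$ contributes at least
$$\Big(\frac6{\pi^2}\,\frac{|J_i|}{n\,|\xi(T)|}-o(1)\Big)N^2 \tag{8}$$
orbits. This proves the first assertion.

Now suppose the fibre is a sphere. The tree dual to the core curves of the $n$ annuli $\Phi^i(R)$ has an automorphism that is transitive on edges, so it is a star. The curves therefore bound $n$ disjoint disks in the sphere. Each disk contains the same total residue, equal to $\pm\xi(T)$.

The residues in a fibre sum to zero, and their absolute values sum to $\|\operatorname{res}\xi\|$. Hence $n|\xi(T)|\le\frac12\|\operatorname{res}\xi\|$. Summing (8) over $i$ proves the second assertion. ∎

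## 7. Proofs of Theorems A and B

### Closing the surface

The mapping torus $Y_S=[0,1]\times S/\big((1,z)\sim(0,f(z))\big)$ carries $\Omega=\omega$ and $V=\partial_t$. Choose a function $\varphi(t)$ equal to $0$ near $0$ and to $1$ near $1$. Then
$$\eta=\beta+d(\varphi g)$$
is a primitive of $\Omega$ on $Y_S$, and $\langle\eta,\cdot\rangle=\mathcal A$. Adding an exact form to $\eta$ does not change this pairing.

Fix a small $\delta>0$. We cap each boundary torus, with control on the new actions. A related extension for the disk appears in [P].

On a boundary torus, choose a circle-valued function $x$ that parametrizes each oriented boundary circle by $\mathbb R/\mathbb Z$. Let $\rho$ be the common time average of $dx(V)$. Averaging $dx$ over a long time interval of the flow, we may assume $|dx(V)-\rho|<\delta$.

Extend $x$ to fibrewise area coordinates $(x,y)$ on a collar $y\le0$. After changing $\eta$ by an exact form, we have on this collar
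$$\Omega=dy\wedge dx-dH\wedge dt,\qquad \eta=(y+b)\,dx+(e-H)\,dt .$$
Here $H=0$ on $y=0$, $H_y=dx(V)$, $b=\int_C\beta$ for a circle $C$ of the cycle, and $e$ is a constant. In particular, every invariant probability measure on this torus has action $A_\partial=b\rho+e$.

Extend $H-\rho y$ smoothly to $y\geq0$. Multiply it there by a cutoff $k_0(y)$ that equals $1$ near $0$, has sufficiently small support, and satisfies $|yk_0'|\le1$. This extends $H$ so that $|H_y-\rho|\le2\delta$ for $y\ge0$, and $H=\rho y$ for $y\ge\delta/2$.

Choose $y_1\in(2\delta,3\delta)$ with $y_1+b\in\mathbb Q$. Attach the region $0\le y\le y_1$ and collapse the $x$-circles at $y=y_1$. The formula for $\Omega$ extends smoothly over this solid torus, and the core is a closed orbit.

Extend $\eta$ by the formula above for $y\le\delta$. For $y\ge\delta$, put
$$\eta=k(y)(dx-\rho\,dt)+A_\partial\,dt,$$
where $k=y+b$ near $\delta$, $k=0$ near $y_1$, and $\int|k'|\le|b|+2\delta$.

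We obtain a closed manifold $Y$ with a Hamiltonian structure $\Omega$ and a smooth form $\eta$. They have the following properties, with constants independent of $\delta$.

**(a)** On each cap, $|\eta(V)-A_\partial|\le C\delta$. On its core, $\eta(V)=A_\partial$.

**(b)** $\Omega$ is exact on the complement of the cores. It is also rational, because $\Omega-d\eta$ is a sum of Thom forms of the cores with coefficients $y_1+b$.

**(c)** $d\eta=h\Omega$ for a smooth $V$-invariant function $h$, and
$$\int_{\text{fibre}}|h|\,\Omega\le2\|\beta\|+O(\delta).$$

Every closed orbit lies in $Y_S$ or in a cap. By (a), the closed convex hull of the values $\langle\eta,\gamma\rangle$ contains $I(f)$ and lies in its $C\delta$-neighbourhood.

### Actions of invariant measures

Apply Proposition 3 to $\eta$ and $-\eta$, and let $\delta\to0$. The caps have area $O(\delta)$, so the Calabi invariant lies in $I(f)$.

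If $S$ has genus zero, the fibre of $Y$ is a sphere. The same proposition then shows that $\mathcal A(\mu)\in I(f)$ for every invariant probability measure $\mu$. Conversely, the set of all actions is a compact interval containing the periodic and boundary actions. It therefore equals $I(f)$.

### The count

Write $d\eta=\Omega_1-\Omega_2$ as in Proposition 7. In any genus we may take $\Omega_1=(K+h)\Omega$ and $\Omega_2=K\Omega$, with $K>\max|h|$. Both are rational by (b).

In genus zero, rationality is automatic, and we take instead
$$\Omega_{1,2}=\tfrac12\big(\sqrt{h^2+\delta^2}\pm h\big)\,\Omega .$$
These forms are closed because $h$ is invariant. By (c), their area is $a_*\le\|\beta\|+O(\delta)$.

Let $J\subset I(f)$ have positive length. Choose finitely many disjoint compact intervals $J_i$ in the interior of $J$, at distance more than $C\delta$ from all boundary actions, with total length $|J|-O(\delta)$. Choose closed orbits $\gamma_1,\gamma_2$ whose $\eta$-values lie below and above all the $J_i$, respectively.

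For small $\varepsilon>0$, take $\xi$ from Proposition 7. Let $Q$ consist of the poles of $\xi$, the cores, and $\gamma_1,\gamma_2$. By (b), Proposition 8 applies to the interior of each $J_i$ shortened by $\varepsilon$ at both ends.

The orbits it produces have $\eta$-value in $J_i$. By (a), they avoid the closed caps. They are therefore interior periodic orbits of $f$ with action in $J_i$. This proves the count in Theorem A.

In particular, $\mathcal S(f)$ is dense in $I(f)$ when $I(f)$ has positive length. If $I(f)$ is a point and $f$ has a periodic orbit, then $\mathcal S(f)=I(f)$ trivially. Theorem A follows.

In genus zero, summing over $i$ and letting $\varepsilon\to0$ gives
$$\liminf_{N\to\infty}\frac{P(N,J)}{N^2}\ge\frac6{\pi^2}\,\frac{|J|-O(\delta)}{\|\beta\|+O(\delta)} .$$
Letting $\delta\to0$ proves Theorem B, and with it Corollary C. ∎
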